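\documentclass[12pt]{article}

\usepackage{amsmath}
\usepackage{amsfonts}
\usepackage{amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\cS}{\mathcal{S}}

\begin{document}

\title{Recovering a generic obstacle and the spectrum of an unknown pulse from the intensity of echoes}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider the inverse problem of finding the shape of a sound-soft obstacle in $\R^3$ from its monostatic cross section, that is, from the modulus of the backscattering amplitude. These are the data recorded by a single distant transducer that cannot measure phase. We prove that there is a residual set of smooth obstacles on which the cross section, in an arbitrarily small frequency band and aperture, determines the obstacle up to a translation. No convexity, connectedness or non-trapping assumption is made, and no reference scatterer is used. The result remains true if the incident pulse is unknown, and then the power spectrum of the pulse is determined as well.
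\end{abstract}

\section{Introduction}
Consider the exterior Dirichlet problem
\begin{eqnarray}\label{scat}
\left\{ \begin{array}{ll}
\Delta u+k^2u=0 &\text{in } \R^3\setminus \overline{D},\\
u=0 &\text{on } \partial D,\\
u=e^{ik\omega\cdot x}+\dfrac{e^{ik|x|}}{|x|}\Big(u^\infty\big(\tfrac{x}{|x|},\omega,k\big)+\mathcal{O}(|x|^{-1})\Big) &\text{as } |x|\to\infty,
\end{array} \right.
\end{eqnarray}
where $k>0$ and $\omega\in S^2$. Here $D$ is an \emph{obstacle}, by which we mean a nonempty bounded open set with $C^\infty$ boundary and connected exterior. Suppose that $D$ is probed by the plane pulse $s(t-\omega\cdot x)$. The \emph{pulse} $s$ is a nonzero real distribution with compact support in $\R$, and $\hat s(k)=\int s(t)e^{ikt}dt$. The power spectrum of the echo that returns to the transducer is
\begin{equation}\label{data}
\Lambda_{s,D}(k,\omega)=|\hat s(k)|^2\,|u^\infty(-\omega,\omega,k)|^2,\qquad (k,\omega)\in\R_+\times S^2.
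\end{equation}
For $s=\delta$ this is, up to the factor $4\pi$, the monostatic cross section of radar and sonar theory. We ask whether $\Lambda_{s,D}$ determines $D$. A translation of $D$ changes $u^\infty$ only by a unimodular factor \cite{KR1}, so the most one can hope to find is the shape and orientation of $D$, together with $|\hat s|$.

The classical approach to this question is through high frequencies. For a strictly convex body the limit of the cross section as $k\to\infty$ gives the Gauss curvature as a function of the normal, and the body is then found by solving Minkowski's problem \cite{Keller, Majda}. If the phase is also measured, the leading singularity of the echo gives the convex hull of a general obstacle; see the survey \cite{PS}. High frequency asymptotics also underlie the recent uniqueness theorem of Li and Liu \cite{LL} for near-field backscattering data with phase. These arguments do not reach the parts of the boundary that lie inside the convex hull.

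For obstacles of general shape, the uniqueness theorems with phaseless far-field data enlarge the experiment. Superpositions of two plane waves are used in \cite{ZZ, XZZ}, and a known reference scatterer is added in \cite{ZG, JLZ}. Moreover, the wave is observed in all directions and not only at the transducer. To our knowledge, no published theorem recovers a general non-convex obstacle from the data \eqref{data}, even generically and even for a known pulse. The loss of phase is a real difficulty here. An analytic function of $k$ is not determined by its modulus on the real axis, because its zeros may be reflected across that axis \cite{KST}.

In this paper we solve the problem for generic obstacles. We do not try to recover the phase. Instead we continue the data to complex frequencies and directions, and examine them at one of the purely imaginary resonances discovered by Lax and Phillips \cite{LP}. There the data have a pole whose leading coefficient is the square of the far-field pattern of the resonant state, multiplied by an unknown function. Generically that function has no multiple factors, so the zeros of the pattern can be read off. They determine the resonant state up to a translation, and the resonant state determines the obstacle.

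We need some notation. For $z\in\C$ let
\[\cS_zf(x):=\int_{\partial D}\frac{e^{-z|x-y|}}{4\pi|x-y|}f(y)\,dS(y),\]
and let $V_z:H^{-1/2}(\partial D)\to H^{1/2}(\partial D)$ be given by $V_zf=\cS_zf|_{\partial D}$. The operators $V_z$ form an entire family and are symmetric for the bilinear pairing $\langle\cdot,\cdot\rangle$. The difference $V_z-V_0$ is compact, and $V_\sigma$ is coercive for $\sigma\ge0$ (see \cite{McLean}). Hence $V_z^{-1}$ is meromorphic in $\C$. Write $e_\xi(x)=e^{\xi\cdot x}$, let
\[\Sigma:=\{\omega\in\C^3:\ \omega\cdot\omega=1\}\]
be the complex sphere, and put
\begin{equation}\label{defB}
B_D(z,\omega):=\langle V_z^{-1}e_{-z\omega},e_{-z\omega}\rangle,\qquad (z,\omega)\in\C\times\Sigma.
\end{equation}
This is the continuation of the backscattering amplitude; see \eqref{back} below. A \emph{multiple curve} of a holomorphic function $b\not\equiv0$ on $\Sigma$ is an irreducible component of $\{b=0\}$ along which $b$ vanishes to order at least two.

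\begin{definition}\label{rate}
A number $\sigma>0$ is a decay rate of $D$ if $\ker V_{-\sigma}\neq\{0\}$, and $\dim\ker V_{-\sigma}$ is its multiplicity. A decay rate is regular if it has multiplicity one and $B_D(\sigma,\cdot)$ has no multiple curves.
\end{definition}

If $V_{-\sigma}f=0$, then $e^{-\sigma t}\cS_{-\sigma}f(x)$ is an outgoing solution of the wave equation that vanishes on $\partial D$. Thus $-i\sigma$ is a purely imaginary resonance. Every obstacle has at least $cr^2$ decay rates in $(0,r]$ for large $r$, counted with multiplicity (Lemma \ref{count}).

\begin{definition}\label{admissible}
An obstacle is admissible if the number of its decay rates in $(0,r]$ that are not regular, counted with multiplicity, is $o(r^2)$ as $r\to\infty$.
\end{definition}

Our main results are the following two theorems.

\begin{theorem}\label{main}
Let $D_1,D_2$ be admissible obstacles and let $s_1,s_2$ be pulses. Suppose that
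\[\Lambda_{s_1,D_1}(k,\omega)=\Lambda_{s_2,D_2}(k,\omega)\]
for all $(k,\omega)$ in a nonempty open subset of $\R_+\times S^2$. Then $D_2=D_1+a$ for some $a\in\R^3$, and $|\hat s_1|=|\hat s_2|$ on $\R$.
\end{theorem}

Theorem \ref{main} differs from the results of \cite{Keller, Majda} in that it recovers the whole boundary, including cavities and components that no ray from the transducer meets before being reflected. It differs from \cite{XZZ, ZG, JLZ} in that it uses one plane wave at a time, one receiver, and no reference object. On the other hand it needs a band of frequencies.

For a small function $h\in C^\infty(\partial D)$, let $D_h$ be the obstacle bounded by $\{y+h(y)\nu(y):y\in\partial D\}$, where $\nu$ is the outer normal. The charts $h\mapsto D_h$ define the $C^\infty$ topology on the set of all obstacles, which is then a Baire space.

\begin{theorem}\label{generic}
The obstacles all of whose decay rates are regular form a residual set in the $C^\infty$ topology. In particular, admissible obstacles are residual and dense.
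\end{theorem}

The generic simplicity of Dirichlet resonances was proved by Xiong \cite{Xiong}, following the work of Klopp and Zworski \cite{KZ} on potentials. We give a short proof of the case we need, since the same computation is used to remove the multiple curves. Generic uniqueness theorems for backscattering by potentials, with phase, go back to \cite{ER, Stefanov}.

We emphasize that both obstacles in Theorem \ref{main} are assumed to be admissible. We have not proved uniqueness for all obstacles; see Remark \ref{limits}.

\section{Uniqueness of the obstacle and the spectrum}
This section contains the proof of Theorem \ref{main}. We begin by expressing the data through $B_D$.

For all $k>0$ outside a discrete set, $V_{-ik}$ is invertible, and the solution of \eqref{scat} is $u=e_{ik\omega}-\cS_{-ik}V_{-ik}^{-1}e_{ik\omega}$. Hence
\begin{equation}\label{back}
u^\infty(-\omega,\omega,k)=-\frac1{4\pi}B_D(-ik,\omega).
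\end{equation}
For real $\omega$ we have $\overline{B_D(z,\omega)}=B_D(\bar z,\omega)$. So if $p_s(z):=\hat s(iz)\hat s(-iz)$, then
\begin{equation}\label{product}
16\pi^2\Lambda_{s,D}(k,\omega)=p_s(z)B_D(z,\omega)B_D(-z,\omega)\quad\text{at } z=-ik.
\end{equation}
The function $p_s$ is entire, of exponential type, and not identically zero. For $\sigma>0$ the function $B_D$ is holomorphic near $\{\sigma\}\times\Sigma$, and coercivity gives
\begin{equation}\label{positive}
B_D(\sigma,\omega)>0\qquad\text{for }\omega\in S^2.
\end{equation}

Fix $\sigma>0$. For $f\in H^{-1/2}(\partial D)$ and $g\in L^2(S^2)$ define
\[\phi_f(\omega):=\langle f,e_{\sigma\omega}\rangle,\qquad Eg(x):=\int_{S^2}e^{\sigma\omega\cdot x}g(\omega)\,d\omega,\qquad Pg(\omega):=g(-\omega).\]
We call $\phi_f$ the \emph{pattern} of $f$. It is holomorphic on $\Sigma$ and satisfies $|\phi_f(\omega)|\le Ce^{C|\omega|}$. Since $\int_{S^2}e^{\sigma\omega\cdot x}d\omega=4\pi\sinh(\sigma|x|)/(\sigma|x|)$, we have
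\begin{equation}\label{jump}
\cS_{-\sigma}f=\cS_\sigma f+c_\sigma EP\phi_f\quad\text{in }\R^3,\qquad c_\sigma:=\frac{\sigma}{8\pi^2}.
\end{equation}
Finally, let
\[f_g:=V_\sigma^{-1}(Eg|_{\partial D}),\qquad Ng:=c_\sigma\phi_{f_g}.\]
The density $f_g$ is smooth, and $N=N(\sigma,D)$ is a compact self-adjoint operator on the real space $L^2(S^2)$.

\begin{lemma}\label{kernel}
The map $g\mapsto f_g$ is an isomorphism from $\ker(P+N)$ onto $\ker V_{-\sigma}$. If $f\in\ker V_{-\sigma}$ is nonzero, then $\phi_f\not\equiv0$.
\end{lemma}
{\bf Proof.} By \eqref{jump}, $V_{-\sigma}f_g=EP(P+N)g$ on $\partial D$. So $\ker(P+N)$ is mapped into $\ker V_{-\sigma}$. The map is injective there, because $f_g=0$ implies $Pg=-Ng=0$. Conversely, let $V_{-\sigma}f=0$ and put $g=-c_\sigma P\phi_f$. Then \eqref{jump} gives $f=f_g$, and $Ng=c_\sigma\phi_f=-Pg$. If $\phi_f\equiv0$, then $g=0$ and so $f=0$. \hfill $\Box$\\

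The next lemma is due to Lax and Phillips \cite{LP}. We include a proof in our notation.

\begin{lemma}\label{count}
There is $c>0$ such that, for all large $r$, the obstacle $D$ has at least $cr^2$ decay rates in $(0,r]$, counted with multiplicity.
\end{lemma}
{\bf Proof.} Let $n(\sigma)$ be the negative index of the form $\langle V_{-\sigma}f,f\rangle$ on real densities. Since $V_{-\sigma}$ is a compact perturbation of the coercive operator $V_0$, the index is finite and $n(0)=0$. It changes only at decay rates, and there by at most the multiplicity. So it suffices to show that $n(\sigma)\ge c\sigma^2$ for large $\sigma$.

We may assume that $\{|x|\le\rho\}\subset D$. Let $Y=\sum Y_l$ be a sum of real spherical harmonics of odd degrees $l$ with $2l+1\le\sigma\rho$. The space of such $Y$ has dimension at least $c\sigma^2$. Let $F$ be the measure $Y(y/\rho)\,dS(y)$ on $\{|y|=\rho\}$, and let $U\in H^1(\R^3)$ solve $(\sigma^2-\Delta)U=F$. Put $f=V_\sigma^{-1}(U|_{\partial D})$. Then $\cS_\sigma f=U$ outside $D$, and therefore $f$ and $F$ have the same pattern. By the Funk--Hecke formula,
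\[\phi_f=4\pi\rho^2\sum i_l(\sigma\rho)Y_l,\qquad i_l(\sigma\rho)\ge\frac{(\sigma\rho)^l}{(2l+1)!!}\ge1,\]
where $i_l$ is the modified spherical Bessel function. By the Dirichlet principle in $D$,
\[\langle V_\sigma f,f\rangle\le\int_{\R^3}\big(|\nabla U|^2+\sigma^2U^2\big)dx\le\langle(-\Delta)^{-1}F,F\rangle\le\rho^3\|Y\|^2.\]
Since $P\phi_f=-\phi_f$, it follows from \eqref{jump} that
\[\langle V_{-\sigma}f,f\rangle\le(\rho^3-2\sigma\rho^4)\|Y\|^2<0\qquad\text{for }Y\ne0.\]
\hfill $\Box$

\begin{lemma}\label{pole}
Let $\sigma$ be a decay rate of multiplicity one, and let the real density $f$ span $\ker V_{-\sigma}$. Then there are an integer $q\ge1$ and a constant $\gamma\ne0$ such that
\[\lim_{z\to\sigma}(z-\sigma)^qB_D(-z,\omega)=\gamma\,\phi_f(\omega)^2\qquad\text{for all }\omega\in\Sigma.\]
\end{lemma}
{\bf Proof.} We have $V_{-z}^{-1}=(z-\sigma)^{-q}(R+\mathcal O(z-\sigma))$ with $q\ge1$ and $R\ne0$. Multiplying by $V_{-z}$ shows that $V_{-\sigma}R=0$, so the range of $R$ is spanned by $f$. Since $R$ is symmetric, $Rv=\gamma\langle f,v\rangle f$ with $\gamma\neq0$. Now use \eqref{defB}. \hfill $\Box$\\

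The following two lemmas show that the zeros of the pattern determine the obstacle up to a translation.

\begin{lemma}\label{quotient}
Let $\phi_1,\phi_2\not\equiv0$ be holomorphic on $\Sigma$, real on $S^2$, and bounded by $Ce^{C|\omega|}$. If they have the same zeros with the same multiplicities, then $\phi_2=\alpha e^{a\cdot\omega}\phi_1$ for some $\alpha\in\R\setminus\{0\}$ and $a\in\R^3$.
\end{lemma}
{\bf Proof.} The complex sphere retracts onto $S^2$, so it is simply connected. Hence $\phi_2=e^g\phi_1$ with $g$ holomorphic on $\Sigma$. A dense open part of $\Sigma$ is parametrized by
\[\omega(\xi,\eta)=\frac{1}{\xi-\eta}\big(1-\xi\eta,\ i(1+\xi\eta),\ \xi+\eta\big),\qquad \xi\ne\eta.\]
For fixed $\eta$ we have
\[\omega=\tau\big(1-\eta^2,\ i(1+\eta^2),\ 2\eta\big)+(-\eta,\ i\eta,\ 1),\qquad\tau=\frac1{\xi-\eta},\]
and this complex line lies in $\Sigma$ for all $\tau\in\C$. If $\phi_1$ does not vanish identically on the line, then Hadamard's factorization theorem shows that $g$ is an affine function of $\tau$ on it. This means that $(\xi-\eta)g$ is affine in $\xi$. The same holds with $\xi$ and $\eta$ exchanged.

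Thus, on a small bidisc on which $\phi_1\ne0$, the function $(\xi-\eta)g$ is a linear combination of $1,\xi,\eta,\xi\eta$. Equivalently, $g=g_0+a\cdot\omega$ there, with $g_0\in\C$ and $a\in\C^3$. By analytic continuation this holds on all of $\Sigma$. Since $e^g$ is real on $S^2$, the imaginary part of $g$ is constant on $S^2$. Hence $a$ and $e^{g_0}$ are real. \hfill $\Box$

\begin{lemma}\label{schiffer}
Let $\sigma$ be a decay rate of both $D_1$ and $D_2$, and let $f_1,f_2$ be nonzero real elements of the corresponding kernels. If $\phi_{f_1}=\phi_{f_2}$, then $D_1=D_2$.
\end{lemma}
{\bf Proof.} This is Schiffer's argument (see \cite[Section 5.1]{CK}) at an imaginary frequency. Let $\psi_j=\cS_{-\sigma}f_j$. This function is continuous on $\R^3$, solves $\Delta\psi_j=\sigma^2\psi_j$ off $\partial D_j$, and vanishes on $\partial D_j$. By the maximum principle it vanishes on $\overline{D_j}$.

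Outside a large ball, the coefficients in the spherical harmonic expansion of $\cS_\sigma f_j$ are determined by those of $\phi_{f_j}$. So by \eqref{jump} we have $\psi_1=\psi_2$ outside that ball. By analyticity $\psi_1=\psi_2$ in the unbounded component $G$ of $\R^3\setminus(\overline{D_1}\cup\overline{D_2})$. Since $\partial G\subset\partial D_1\cup\partial D_2$, we get $\psi_1=0$ on $\partial G$.

The open set $W=\R^3\setminus(\overline G\cup\overline{D_1})$ is bounded, and $\psi_1=0$ on $\partial W$. By the maximum principle $\psi_1=0$ in $W$. If $W$ were nonempty, then $\psi_1$ would vanish in the connected exterior of $D_1$, and the jump relation would give $f_1=0$. Hence $W$ is empty. As $D_2\cap\overline G=\emptyset$, it follows that $D_2\subset\overline{D_1}$, and so $D_2\subset D_1$. The opposite inclusion follows by symmetry. \hfill $\Box$\\ \\
{\bf Proof of Theorem \ref{main}.} Write $B_j=B_{D_j}$ and $p_j=p_{s_j}$. An open subset of $S^2$ is a set of uniqueness for holomorphic functions on $\Sigma$. So \eqref{product} and analytic continuation, first in $z$ and then in $\omega$, give
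\begin{equation}\label{identity}
p_1(z)B_1(z,\omega)B_1(-z,\omega)=p_2(z)B_2(z,\omega)B_2(-z,\omega)\qquad\text{on }\C\times\Sigma.
\end{equation}

By Lemma \ref{count} and the admissibility of $D_1$, there are at least $cr^2/2$ distinct regular decay rates of $D_1$ in $(0,r]$ when $r$ is large. The function $p_1$ has only $\mathcal O(r)$ zeros in this interval. Let $\sigma$ be a regular decay rate of $D_1$ with $p_1(\sigma)\ne0$. By \eqref{positive} and Lemmas \ref{kernel} and \ref{pole}, the left side of \eqref{identity} has a pole along $z=\sigma$. Hence $\sigma$ is a decay rate of $D_2$. Since only $o(r^2)$ decay rates of $D_2$ in $(0,r]$ fail to be regular, we can choose $\sigma$ to be regular for both obstacles.

Let $f_j$ be a real density spanning $\ker V_{-\sigma}$ for $D_j$. Put $\phi_j=\phi_{f_j}$ and $b_j=B_j(\sigma,\cdot)$. None of these four functions vanishes identically. Comparing the leading Laurent coefficients of \eqref{identity} at $z=\sigma$, we obtain from Lemma \ref{pole} that
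\begin{equation}\label{key}
\phi_1^2\,b_1=\gamma\,\phi_2^2\,b_2\qquad\text{on }\Sigma
\end{equation}
for a constant $\gamma\ne0$. Along any irreducible curve $Z\subset\Sigma$ we therefore have
\[2\operatorname{ord}_Z\phi_1+\operatorname{ord}_Zb_1=2\operatorname{ord}_Z\phi_2+\operatorname{ord}_Zb_2.\]
Because $\sigma$ is regular, $\operatorname{ord}_Zb_j\in\{0,1\}$. Hence $\operatorname{ord}_Z\phi_1=\operatorname{ord}_Z\phi_2$.

By Lemma \ref{quotient}, $\phi_2=\alpha e^{\sigma a\cdot\omega}\phi_1$ with real $\alpha\ne0$ and $a\in\R^3$. The right side is the pattern of the density $\alpha f_1(\cdot-a)$, which lies in $\ker V_{-\sigma}$ for the obstacle $D_1+a$. Lemma \ref{schiffer} now gives $D_2=D_1+a$.

Finally, $B_2(z,\omega)=e^{-2za\cdot\omega}B_1(z,\omega)$. So the products $B_j(z,\omega)B_j(-z,\omega)$ are equal, and they are not identically zero by \eqref{positive}. It follows from \eqref{identity} that $p_1=p_2$, that is, $|\hat s_1|=|\hat s_2|$. \hfill $\Box$

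\begin{corollary}\label{cor}
Let $D$ be admissible and let $R\in O(3)$. If $\Lambda_{s,D}(k,R\omega)=\Lambda_{s,D}(k,\omega)$ on a nonempty open set, then $RD$ is a translate of $D$.
\end{corollary}
{\bf Proof.} The obstacle $R^{-1}D$ is admissible, and its data are $\Lambda_{s,D}(k,R\omega)$. Apply Theorem \ref{main}. \hfill $\Box$\\

In particular the echoes distinguish $D$ from $-D$ unless $D$ has a centre of symmetry. The modulus of a Fourier transform, which is what the Born approximation would give, can never do this.

\begin{remark}\label{limits}
The proof needs only one decay rate that is regular for both obstacles and is not a zero of $p_1$. It gives no conclusion if all decay rates are multiple, as happens for a ball. At a multiple decay rate the square in Lemma \ref{pole} is replaced by a quadratic expression in several patterns, from which we cannot recover the individual patterns. For the same reason we do not exclude that an admissible obstacle has the same data as one that is not admissible. We expect Theorem \ref{main} to hold for all obstacles, but we have not been able to prove this.
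\end{remark}

\section{Genericity of admissible obstacles}
In this section we prove Theorem \ref{generic}. We first remove multiple decay rates, and then multiple curves.

Pull back the operator $V_z$ of $D_h$ to $\partial D$ by the map $y\mapsto y+h(y)\nu(y)$. The resulting operator and its $z$-derivatives depend continuously on $(z,h)$ in the operator norm. For fixed $h$, the operator belonging to $D_{th}$ is a smooth function of $(z,t)$. These are standard properties of boundary integral operators; see \cite{Potthast, CL}. For $\sigma>0$ they are inherited by $N(\sigma,D_h)$, and by $B_{D_h}(\sigma,\cdot)$ locally uniformly on $\Sigma$.

For an entire solution $v$ of $\Delta v=\sigma^2v$ and $f=V_\sigma^{-1}v$, the function $u=v-\cS_\sigma f$ vanishes on $\overline D$ and has exterior normal derivative $f$. We will use Hadamard's variational formula in the following form.

\begin{lemma}\label{hadamard}
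Let $\sigma>0$, and let $v,v'$ be complex-valued entire solutions of $\Delta v=\sigma^2v$. Let $Q(t)=\langle V_\sigma^{-1}v,v'\rangle$, computed on $\partial D_{th}$. Then
\[Q'(0)=\int_{\partial D}h\,ff'\,dS,\qquad f=V_\sigma^{-1}v,\quad f'=V_\sigma^{-1}v'.\]
\end{lemma}
{\bf Proof.} Both sides are linear in $h$, so we may assume that $h>0$. For small $t>0$ let $f'_t$ be the density of $v'$ on $\partial D_{th}$. Its single layer potential equals $v'$ in $D_{th}\supset\partial D$. With $u=v-\cS_\sigma f$ it follows that
\[\int_{\partial D_{th}}f'_t\,u\,dS=Q(t)-\langle f,v'\rangle=Q(t)-Q(0).\]
Since $u(y+th\nu)=th(y)f(y)+\mathcal O(t^2)$ in $C^\infty(\partial D)$, the formula follows on dividing by $t$. \hfill $\Box$\\

Fix $D$, $h$, and a decay rate $\sigma_0$ of $D$. Let $M(\sigma,t)=P+N(\sigma,D_{th})$ and $K=\ker M(\sigma_0,0)$. The operator $M$ is self-adjoint and Fredholm. For $(\sigma,t)$ near $(\sigma_0,0)$ and $g\in K$, there is a unique $\tilde g\in g+K^\perp$ with $M\tilde g\in K$. Define a symmetric form on $K$ by
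\[m(\sigma,t)(g,g'):=\langle M\tilde g,\tilde g'\rangle.\]
Then $g\mapsto\tilde g$ maps $\ker m$ onto $\ker M$. So by Lemma \ref{kernel}, the multiplicity of $\sigma$ for $D_{th}$ is $\dim\ker m(\sigma,t)$. The derivatives of $\tilde g$ lie in $K^\perp$, and hence
\begin{equation}\label{dm}
\partial m(g,g')=\langle(\partial N)\tilde g,\tilde g'\rangle,\qquad\partial\in\{\partial_\sigma,\partial_t\}.
\end{equation}
In particular, by Lemma \ref{hadamard},
\begin{equation}\label{Ah}
A_h(g,g'):=\partial_tm(\sigma_0,0)(g,g')=c_{\sigma_0}\int_{\partial D}h\,f_gf_{g'}\,dS.
\end{equation}

For $n\in\N$ let $I_n=[1/n,n]$. Let $\mathcal G_n$ be the set of obstacles for which every decay rate $\sigma\in I_n$ has multiplicity one and satisfies $\langle\partial_\sigma N g,g\rangle\ne0$, where $g$ spans $\ker(P+N)$.

\begin{proposition}\label{simple}
The set $\mathcal G_n$ is open and dense.
\end{proposition}
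{\bf Proof.} Suppose that $D_j\to D$, $\sigma_j\to\sigma$, and that $g_j\in\ker(P+N(\sigma_j,D_j))$ are unit vectors. Since $g_j=-PN(\sigma_j,D_j)g_j$, a subsequence converges to a unit vector in $\ker(P+N(\sigma,D))$. It follows that the multiplicity is upper semicontinuous in $(\sigma,D)$, and that the complement of $\mathcal G_n$ is closed.

Let $\mathcal U$ be a nonempty open set of obstacles. Choose $D\in\mathcal U$ for which the largest multiplicity $p$ of a decay rate in $I_n$ is as small as possible. We claim that $p\le1$.

Suppose that $p\ge2$, and let $\sigma_0\in I_n$ have multiplicity $p$. The form $m(\sigma,0)$ does not depend on $h$ and is analytic in $\sigma$. It is not identically zero, since decay rates are isolated. Thus
\[m(\sigma,0)=(\sigma-\sigma_0)^q\big(m_q+o(1)\big),\qquad m_q\ne0.\]
The functions $h$ with $A_h\in\R m_q$ form a proper subspace of $C^\infty(\partial D)$. Otherwise \eqref{Ah} would show that $\ell_y\otimes\ell_y\in\R m_q$ for every $y\in\partial D$, where $\ell_y(g)=f_g(y)$. All the functionals $\ell_y$ would then be multiples of a single one. This is impossible, because $g\mapsto f_g$ is injective on $K$ and $\dim K\ge2$.

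There are finitely many such $\sigma_0$, so we can choose $h$ with $A_h\notin\R m_q$ for each of them. By the minimality of $p$, there are $t_j\to0$, $t_j\ne0$, such that $D_{t_jh}$ has a decay rate $\sigma_j\in I_n$ of multiplicity at least $p$. After passing to a subsequence, $\sigma_j$ tends to one of the numbers $\sigma_0$. Then $m(\sigma_j,t_j)=0$ for large $j$, that is,
\[(\sigma_j-\sigma_0)^q\big(m_q+o(1)\big)+t_j\big(A_h+o(1)\big)=0.\]
Dividing by $t_j$ gives $A_h\in\R m_q$, a contradiction. This proves the claim.

Now take $h=1$. Near each decay rate $\sigma_0\in I_n$ of $D$, the form $m$ is a scalar, and $\partial_tm>0$ by \eqref{Ah}. So the zero set of $m$ is locally a smooth graph $t=T(\sigma)$. By Sard's theorem, there are arbitrarily small $t$ that are regular values of all these finitely many functions $T$. For such $t$ we have $\partial_\sigma m=-T'\partial_tm\ne0$ at every decay rate of $D_{th}$ in $I_n$. By \eqref{dm}, $D_{th}\in\mathcal G_n\cap\mathcal U$. \hfill $\Box$\\

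We turn to the multiple curves. The first lemma describes how they behave under limits.

\begin{lemma}\label{curves}
Let $b_j\to b\not\equiv0$ be holomorphic functions converging locally uniformly on $\Sigma$. Suppose that $b_j$ has a multiple curve through a point $\omega_j$, and that $\omega_j\to\omega_0$.
\begin{enumerate}
\item[(a)] The function $b$ has a multiple curve through $\omega_0$.
\item[(b)] If $t_j\to0$ and $(b_j-b)/t_j\to\dot b$ locally uniformly, then $\dot b$ vanishes identically on some irreducible component of $\{b=0\}$ through $\omega_0$.
\end{enumerate}
\end{lemma}
{\bf Proof.} Clearly $b(\omega_0)=0$. Choose coordinates $(w,\tau)$ centred at $\omega_0$ and a closed bidisc $\{|w|\le\rho,\ |\tau|\le\rho'\}$ with two properties: $b\ne0$ where $|w|=\rho$, and every component of $\{b=0\}$ that meets the bidisc passes through $\omega_0$. For large $j$ we also have $b_j\ne0$ where $|w|=\rho$. The part of the multiple curve of $b_j$ in the open bidisc is nonempty and projects properly to the $\tau$-disc, with finite fibres. Hence it projects onto that disc. So for every $|\tau|<\rho'$ the function $b_j(\cdot,\tau)$ has a multiple zero $w_j$ with $|w_j|<\rho$.

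In the limit, $b(\cdot,\tau)$ has a multiple zero for every $\tau$. Therefore $\partial_wb$ vanishes along a branch of $\{b=0\}$. Near a generic point this branch is a graph over $\tau$, and so $db=0$ along it. This proves (a).

Suppose that the conclusion of (b) fails. Then $b$ and $\dot b$ have finitely many common zeros in the bidisc, and we fix a value of $\tau$ that avoids them. After passing to a subsequence, $w_j\to w_*$, where $b(w_*,\tau)=0$ and $\dot b(w_*,\tau)\ne0$. The equations $b_j=\partial_wb_j=0$ at $(w_j,\tau)$ give
\[b(w_j,\tau)=-t_j\big(\dot b(w_*,\tau)+o(1)\big),\qquad\partial_wb(w_j,\tau)=\mathcal O(t_j).\]
Thus $\partial_wb/b$ stays bounded at the points $(w_j,\tau)$. But this logarithmic derivative has a pole at $w_*$, a contradiction. \hfill $\Box$

\begin{lemma}\label{independent}
Let $\sigma>0$, $\omega\in\Sigma$ and $0\neq g\in\ker(P+N)$. Put $f^\omega=V_\sigma^{-1}e_{-\sigma\omega}$. Then there is no constant $C\in\C$ such that $(f^\omega)^2=Cf_g^2$ on $\partial D$.
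\end{lemma}
{\bf Proof.} Suppose that there is such a constant. On a small connected open subset of $\partial D$ on which $f_g\ne0$, we then have $f^\omega=\kappa f_g$ for a constant $\kappa$. The function
\[(e_{-\sigma\omega}-\kappa Eg)-\cS_\sigma(f^\omega-\kappa f_g)\]
has zero Cauchy data on that subset. By unique continuation it vanishes in the exterior of $D$. Hence the entire solution $e_{-\sigma\omega}-\kappa Eg$ tends to zero at infinity, and by the maximum principle it is identically zero.

Since $|\operatorname{Re}\omega|\ge1$, we have $|e_{-\sigma\omega}(x)|\ge e^{\sigma|x|}$ along a ray. On the other hand, the Cauchy--Schwarz inequality gives $|Eg(x)|=\mathcal O(|x|^{-1/2}e^{\sigma|x|})$. This is a contradiction. \hfill $\Box$\\

Let $\Sigma_n=\{\omega\in\Sigma:|\omega|\le n\}$. Let $\mathcal Q_n$ be the set of obstacles that have a decay rate $\sigma\in I_n$ for which $B_D(\sigma,\cdot)$ has a multiple curve meeting $\Sigma_n$.

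\begin{proposition}\label{squarefree}
The set $\mathcal Q_n$ is closed and has empty interior.
\end{proposition}
{\bf Proof.} That $\mathcal Q_n$ is closed follows from \eqref{positive}, Lemma \ref{curves}(a), the upper semicontinuity of the multiplicity, and the compactness of $I_n$ and $\Sigma_n$. By Proposition \ref{simple}, it remains to approximate a given $D\in\mathcal G_n$ by obstacles outside $\mathcal Q_n$.

Let $\sigma_1,\dots,\sigma_J$ be the decay rates of $D$ in $I_n$. Let $g_i$ span the kernel of $P+N$ at $\sigma_i$, and put $f_i=f_{g_i}$. By \eqref{dm}, \eqref{Ah} and the implicit function theorem, $\sigma_i$ continues to a smooth family $\sigma_i(t)$ of decay rates of $D_{th}$, with
\[\sigma_i'(0)=\beta_i\int_{\partial D}hf_i^2\,dS\]
for a constant $\beta_i$ that does not depend on $h$. For small $t$, every decay rate of $D_{th}$ in $I_n$ is one of the $\sigma_i(t)$.

Let $b_{i,t}=B_{D_{th}}(\sigma_i(t),\cdot)$. By Lemma \ref{hadamard}, its derivative at $t=0$ is
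\[\dot b_i(\omega)=\int_{\partial D}h\,\Big((f^\omega)^2+\beta_i\,\partial_zB_D(\sigma_i,\omega)\,f_i^2\Big)dS,\]
where $f^\omega$ is computed at $\sigma_i$. By Lemma \ref{independent}, for each fixed $\omega\in\Sigma$ this is a nonzero linear functional of $h$.

Only finitely many irreducible components of $\{b_{i,0}=0\}$ meet $\Sigma_n$. Pick one point on each of them, and choose $h$ so that $\dot b_i\ne0$ at all these points, for every $i$. Suppose that $D_{t_jh}\in\mathcal Q_n$ for a sequence $t_j\to0$ with $t_j\ne0$. After passing to a subsequence, there is an index $i$ such that $b_{i,t_j}$ has a multiple curve through a point $\omega_j\to\omega_0\in\Sigma_n$. By Lemma \ref{curves}(b), $\dot b_i$ vanishes on a component of $\{b_{i,0}=0\}$ through $\omega_0$. This contradicts the choice of $h$. Hence $D_{th}\notin\mathcal Q_n$ for all small $t\ne0$. \hfill $\Box$\\ \\
{\bf Proof of Theorem \ref{generic}.} By Propositions \ref{simple} and \ref{squarefree}, each set $\mathcal G_n\setminus\mathcal Q_n$ is open and dense. If an obstacle belongs to all of these sets, then all its decay rates are regular. The intersection is dense by Baire's theorem. \hfill $\Box$

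\end{document}
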